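\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\chat}{\widehat{C}}
\newcommand{\zhat}{\hat{z}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\Garb}{\mathsf{Garb}}
\newcommand{\Eval}{\mathsf{Eval}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\nc}{\mathrm{NC}}
\newcommand{\acz}{\mathrm{AC}^0}
\newcommand{\accz}{\mathrm{ACC}^0}
\newcommand{\tcz}{\mathrm{TC}^0}
\newcommand{\Ptime}{\mathrm{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

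\title{Leakage resilience from any average-case lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that any encoding that hides one bit from a class of leakage functions yields a compiler that protects arbitrary stateful circuits against continual leakage from that class. The compiler uses no secure hardware, needs no algebraic structure in the encoding, and is secure against computationally unbounded adversaries. It follows that, for each of $\acz[p]$, $\accz$, $\tcz$, $\nc^i$ and $\nc$, a leakage-resilient compiler exists if and only if some function with polynomial-size circuits is hard on average for the class. If one-way functions exist, then leakage from $\nc$ can be withstood (infinitely often) if and only if $\Ptime \not\subseteq \nc$. Earlier compilers reached $\nc^1$, and relied on the hardness of specific algebraic problems.

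Our compiler evaluates each gate from a one-time truth table whose preparation is spread over earlier invocations of the circuit. The analysis uses the Cauchy--Schwarz inequality to remove the invocations that can see inside the encoding.
\end{abstract}

\section{Introduction}

{\em Leakage-resilient cryptography} asks whether a device can keep a secret from an adversary who observes part of its internal computation. In the formulation of Ishai, Sahai and Wagner \cite{ISW03} and Faust et al.\ \cite{FRRTV10}, the device is a {\em stateful circuit} $C$ with a secret initial state $k_0$. Its $t$th invocation receives an input $x_t$ and fresh coins $\rho_t$, and computes an output and a new state $(y_t,k_t) = C(k_{t-1},x_t;\rho_t)$. Gates have fan-in two, and $|C|$ denotes the number of wires.

\begin{definition}\label{def:compiler}
A {\em compiler} maps $C$ to a stateful circuit $\chat$ and a randomized {\em setup} that turns $k_0$ into an initial state for $\chat$. The outputs of $C$ and $\chat$ must be identically distributed on every sequence of inputs.

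Let $\cL$ be a set of functions from the wire values of $\chat$ to $\zo^\lambda$. In each of $q$ rounds, a computationally unbounded adversary adaptively picks an input $x_t$ and a function $\ell_t \in \cL$. It receives $y_t$ and the value of $\ell_t$ on all wires of that invocation, including its coins and its old and new state. We call $\chat$ {\em $(\cL,q,\delta)$-resilient} if there is an efficient simulator with the following property. It is given $C$ and, one at a time, the pairs $(x_t,y_t)$ of an execution of $C$ from $k_0$. It answers each pair with wire values for $\chat$. For every $k_0$ and every adversary, the real and simulated views have statistical distance at most $\delta$.
\end{definition}

Only the setup, which runs once, is free of leakage. Several known compilers also assume {\em secure hardware}, meaning gates that sample from some distribution in every invocation without exposing their internal wires.

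No compiler withstands all polynomial-time leakage \cite{BGIRSVY01}, and the known positive results advance one complexity class at a time. Faust et al.\ \cite{FRRTV10} handled $\acz$ with secure hardware. Rothblum \cite{Rot12} removed the hardware under a conjecture, and Bogdanov, Ishai and Srinivasan \cite{BIS19} did so unconditionally. Miles and Viola \cite{MV13} gave a compiler based on iterated group products, again with secure hardware, and Miles \cite{Mil14} proved that it withstands $\nc^1$ if $\nc^1 \neq \mathrm{L}$. Wang weakened the assumption to $\oplus\mathrm{L} \not\subseteq \nc^1$ \cite{Wan25} and recently removed the hardware \cite{Wan26}.

These compilers draw their hardness from parity, group products or linear algebra, and they use the algebraic structure of the hard problem to compute on encoded data. All of these problems lie in $\nc^2$. We know of no earlier compiler without secure hardware that withstands $\nc^2$, even under cryptographic assumptions. Thus two questions remain. {\em Which classes below $\Ptime$ can be withstood? And is algebraic structure needed, or is hardness alone enough?}

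\subsection{Our results}

We show that hardness alone is enough, for every class. The only ingredient of our compiler is a way to store one bit.

\begin{definition}\label{def:encoding}
An {\em encoding} consists of a randomized circuit $\Enc$ and a circuit $\Dec$ such that $\Dec(\Enc(b)) = b$ always holds for $b \in \zo$. Its {\em size} is the total size of the two circuits. It {\em $\eps$-fools} a Boolean function $h$ if $|\Pr[h(\Enc(0)) = 1] - \Pr[h(\Enc(1)) = 1]| \leq \eps$.

A {\em projection} is a map in which each output bit is a constant or one of the input bits. An {\em $\cL$-test of width $a$} is a conjunction of at most $a$ conditions of the form $\ell(\pi(\cdot)) = \tau$, where $\ell \in \cL$, $\pi$ is a projection and $\tau \in \zo^\lambda$.
\end{definition}

A test sees only the output of $\Enc$. Nothing is assumed about leakage from the wires of $\Enc$ or $\Dec$, and the encoding need not be homomorphic or refreshable.

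\begin{theorem}\label{thm:main}
For every encoding of size $\sigma$ and every $n \geq 1$ there is a compiler, using no secure hardware, for which $\chat$ and its setup have size $O(|C| \cdot (n^4 + n^2\sigma))$ and the following holds. Let $\cL$ be any set of functions with $\lambda$ output bits such that the encoding $\eps$-fools every $\cL$-test of width $8$. Then for every $q$, $\chat$ is $(\cL,q,\delta)$-resilient with
$$\delta = O\left( q \cdot 2^{6\lambda} \cdot \left( |C| \, n^2 \, (\eps + 2^{-n}) \right)^{1/4} \right).$$
\end{theorem}

The compiler does not depend on $\cL$, $\lambda$ or $q$. To state the consequences, let $\cC$ be one of the non-uniform classes $\acz$, $\acz[p]$, $\accz$, $\tcz$, $\nc^i$ ($i \geq 1$) and $\nc$. Write $\cC_c(n)$ for the functions computed by circuits of the corresponding type with size at most $n^c$. The depth is at most $c$ for the constant-depth classes, $c\log^i n$ for $\nc^i$, and $c \log^c n$ for $\nc$. For $\accz$ the moduli are also at most $c$.

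Consider a family of compilers, indexed by $n$, whose circuits and setups have size $\poly(|C|,n)$. It {\em withstands $\cC$} if, for every $c$ and all large $n$, its error is at most $n^{-c}$ whenever $|C|, q \leq n^c$ and each leakage function has at most $c\log n$ output bits, each in $\cC_c(n)$. The {\em correlation} of $f$ and $h$ on a distribution $X$ is $|\E[(-1)^{f(X)+h(X)}]|$.

\begin{corollary}\label{cor:equiv}
For each class $\cC$ above, the following are equivalent.
\begin{enumerate}[(i)]
\item Some family of compilers withstands $\cC$.
\item There are Boolean functions $f_n$ and distributions $X_n$, computed and sampled by circuits of size $\poly(n)$, such that for every $c$ and all large $n$, every function in $\cC_c(n)$ has correlation at most $n^{-c}$ with $f_n$ on $X_n$.
\end{enumerate}
If (ii) holds with $2^{-n^\gamma}$ in place of $n^{-c}$, for a constant $0 < \gamma \leq 1$, then the compiler tolerates $n^\gamma/25$ bits of leakage per invocation with error $2^{-\Omega(n^\gamma)}$.
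\end{corollary}

So our compiler works under the weakest possible assumption. This is new already for $\nc^1$, where the hard function may now be anywhere in $\Ptime/\poly$ and not only in $\oplus\mathrm{L}$.

Given one-way functions, a worst-case separation suffices. A separation guarantees hardness only at infinitely many lengths. So, as in \cite{Mil14}, we say that $\cC$ is withstood {\em infinitely often} if the definition above holds with ``infinitely many $n$'' in place of ``all large $n$''.

\begin{corollary}\label{cor:worst}
Assume that there are one-way functions secure against polynomial-size circuits, and let $\cC$ be $\tcz$, $\nc^i$ or $\nc$. Then some family of compilers withstands $\cC$ infinitely often if and only if $\Ptime \not\subseteq \cC$.
\end{corollary}

The adversary here is still computationally unbounded, since the one-way function is used only against the leakage functions. Finally, proven average-case lower bounds give unconditional compilers. We illustrate this with the recent correlation bounds of Chattopadhyay et al.\ \cite{CHLLTV26}.

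\begin{corollary}\label{cor:acp}
Fix a prime $p$ and a depth $a$. For every $\lambda \geq 1$ there is a compiler with $|\chat| \leq |C| \cdot \poly(\lambda)$ such that $\chat$ is $(\cL,2^\lambda,2^{-\lambda})$-resilient whenever $|C| \leq 2^\lambda$. Here $\cL$ consists of the functions with $\lambda$ output bits, each computed by an $\acz[p]$ circuit of depth $a$ and size $2^\lambda$.
\end{corollary}

We have not seen Corollary \ref{cor:acp} stated before, although it may also be possible to obtain it by combining \cite{CHLLTV26} with the reductions inside earlier compilers.

\paragraph{On the limits of the theorem.}
Because of the factor $2^{6\lambda}$, hardness that is merely superpolynomial gives logarithmically many bits of leakage per invocation, as in \cite{Mil14}. Polynomially many bits require the stronger hypothesis at the end of Corollary \ref{cor:equiv}. The total leakage over all invocations may far exceed $|\chat|$ in either case.

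We do not know how to remove the one-way functions from Corollary \ref{cor:worst}. By Corollary \ref{cor:equiv}, this amounts to deriving average-case hardness of $\Ptime/\poly$ against $\cC$ from worst-case hardness. We also make essential use of a standard feature of the model: each leakage function sees one invocation, and whatever is not written to the new state is erased.

\subsection{Techniques}

\paragraph{One-time tables.}
We start from the one-time truth tables used in secure computation \cite{IKMOP13,DNNR17}. Every wire $w$ gets a secret random mask $r_w$, and the circuit handles only masked values. A gate $g$ with input wires $w_1,w_2$ and output wire $w_3$ is evaluated by looking up one of the four bits
$$g(i + r_{w_1},\ i' + r_{w_2}) + r_{w_3}, \qquad i,i' \in \F_2.$$
The entry that is looked up is harmless, but the other three must stay hidden.

Suppose that a trusted party supplied fresh encoded tables for every invocation. The circuit could then decode just the entries it needs, and the leakage would be too weak to decode the rest. This is how one-time programs resist leakage \cite{GKR08}, with the encoding in the role of unread memory. The difficulty is that our circuit must manufacture its own tables, and the wires of $\Enc$ show what is being encoded.

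\paragraph{Spreading the work over time.}
We prepare the tables for invocation $t$ during invocations $t-4$ and $t-2$. Each mask is an inner product $r_w = \ip{u_w}{v_w}$, where $u_w$ is drawn in the earlier invocation and $v_w$ in the later one. Using tensor products as in \cite{DF12}, each table entry is then an inner product $\ip{\alpha}{\beta}$, where $\alpha$ depends on the $u_w$ and $\beta$ on the $v_w$.

Invocation $t-4$ picks a long random key $s$ and a random matrix $M$ with $s^\top M = \alpha^\top$, and stores $M$ and $\Enc(s)$. Invocation $t-2$ replaces $M$ by $c = M\beta$. Invocation $t$, if it needs this entry, decodes $s$ and computes $\ip{s}{c} = \ip{\alpha}{\beta}$.

\begin{center}
\begin{tabular}{c|c|c|c}
invocation & sees in the clear & sees only encoded & does not see \\ \hline
$t-4$ & $u$, $s$, $M$ & & $v$, $c$ \\
$t-2$ & $v$, $M$, $c$ & all keys & $u$ \\
$t$ & $c$, the needed keys & the other keys & $u$, $v$, $M$
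\end{tabular}
\end{center}

The passage from $(\alpha,\beta)$ to $(s,M\beta)$ also appears as the ``shortening'' step of Dziembowski and Faust \cite{DF26}. That work, like \cite{GR12,IS25,Kaz26}, divides each invocation into parts to which the leakage has only separate access. Here one leakage function sees the entire invocation. The separation comes from time and from the encoding, which carries $s$ past invocation $t-2$ in the manner of a time-lock puzzle.

\paragraph{Removing the players who see too much.}
Regard the three rows of the table as three players. We cannot directly invoke the security of the encoding, because the first and third players see the keys. However, each of them is missing something else. Following Babai, Nisan and Szegedy \cite{BNS92}, we remove the first player by applying Cauchy--Schwarz and duplicating $v$. No remaining player sees the unused keys in the clear, so their encodings can be replaced by encodings of zero. A second application removes the third player and duplicates $M$, after which the other keys can be replaced as well. Four copies of the middle player remain. The keys are long enough that these copies together know almost nothing about the masks.

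\paragraph{Simulation.}
The simulator must produce consistent wire values with a prescribed output. For this we add a trapdoor branch to $C$, in the style of \cite{FLS99}. A hidden flag, which is $0$ in real executions, makes the circuit copy its output and next state from its coins. The branch also lets us switch from simulated to real invocations one at a time, so that each hybrid step involves only six leakage functions.

\paragraph{Organization.}
We construct the compiler in \S\ref{sec:compiler} and prove its security in \S\ref{sec:security}. These two sections establish Theorem \ref{thm:main} and rely on no outside results. The corollaries are derived in \S\ref{sec:corollaries}.

\section{The compiler}\label{sec:compiler}

In this section we build $\chat$ and check its size and correctness. Arithmetic on bits is over $\F_2$. Let $K_a$ be the set of vectors in $\F_2^{a+1}$ whose first coordinate is $1$. We refer to the state of $\chat$ as its {\em memory}.

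\paragraph{The trapdoor circuit.}
Define a stateful circuit $D$ with state $(k,\phi)$, where $\phi$ is one bit, and with coins $(\rho,y^*,k^*,\phi^*)$. On input $x$ it acts as follows.
\begin{itemize}
\item If $\phi = 0$, it computes $(y,k') = C(k,x;\rho)$, outputs $y$, and moves to state $(k',0)$.
\item If $\phi = 1$, it outputs $y^*$ and moves to state $(k^*,\phi^*)$.
\end{itemize}
We have $|D| = O(|C|)$. By adding copy gates, we may assume that the output wires and new-state wires are outputs of distinct gates and feed no gate of $D$.

Let $D_1,D_2,\ldots$ be copies of $D$, one for each invocation. Let $W_t$ be the set of new-state wires of $D_t$, which we identify with the old-state wires of $D_{t+1}$. Let $W_0$ be the set of old-state wires of $D_1$. Input and output wires are {\em public}, and all other wires are {\em private}.

\paragraph{Masks and entries.}
Each wire $w$ has a vector $u_w$, which is uniform in $K_n$ if $w$ is private and is $0$ if $w$ is public. It also has a uniform vector $v_w \in \F_2^{n+1}$. All of these are independent. The {\em mask} of $w$ is $r_w := \ip{u_w}{v_w}$. It is $0$ on public wires, and on private wires it is uniform and independent of $u_w$.

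Let $g$ be a gate with input wires $w_1,w_2$ and output wire $w_3$. It has four {\em entries} $e = (g,i,i')$, for $i,i' \in \F_2$, and the {\em value} of $e$ is
$$T_e := g(i + r_{w_1},\ i' + r_{w_2}) + r_{w_3}.$$
Write $g(i+\xi,i'+\xi') = \gamma_0 + \gamma_1 \xi + \gamma_2 \xi' + \gamma_3 \xi\xi'$ for bits $\xi,\xi'$, and put
\begin{align*}
\alpha_e &:= (\gamma_0,\ \gamma_1 u_{w_1},\ \gamma_2 u_{w_2},\ \gamma_3\, u_{w_1} \otimes u_{w_2},\ u_{w_3}), \\
\beta_e &:= (1,\ v_{w_1},\ v_{w_2},\ v_{w_1} \otimes v_{w_2},\ v_{w_3}).
\end{align*}
These vectors have length $m := (n+1)^2 + 3(n+1) + 1$, and $\ip{\alpha_e}{\beta_e} = T_e$. Let $d := 2m+n$. Independently for each entry $e$ we generate the following.
\begin{itemize}
\item A uniform {\em key} $s_e \in K_d$.
\item A matrix $M_e \in \F_2^{(d+1)\times m}$, uniform subject to $s_e^\top M_e = \alpha_e^\top$. (Its last $d$ rows are uniform, and the first row is solved for.)
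\item A {\em seal} $S_e$, consisting of independent encodings of the last $d$ bits of $s_e$.
\item The vector $c_e := M_e\beta_e$.
\end{itemize}
By construction,
\begin{equation}\label{eq:open}
\ip{s_e}{c_e} = \ip{\alpha_e}{\beta_e} = T_e.
\end{equation}

\paragraph{The three stages.}
Each copy $D_t$ is processed in three stages.
\begin{enumerate}
\item Read $u_w$ from memory for $w \in W_{t-1}$, and draw $u_w$ for the other wires of $D_t$. Generate $s_e$, $M_e$ and $S_e$ for each entry $e$ of $D_t$.
\item Read $v_w$ from memory for $w \in W_{t-1}$, and draw $v_w$ for the other wires of $D_t$. Compute $c_e$ for each entry $e$ of $D_t$.
\item Compute a {\em masked value} $\zhat_w$ for each wire of $D_t$. On $W_{t-1}$ it is read from memory, on the input wires it is $x_t$, and on the coin wires it is a fresh random bit. For each gate $g$ in topological order, {\em open} the entry $e = (g,\zhat_{w_1},\zhat_{w_2})$: select $(c_e,S_e)$, decode $s_e$, and set $\zhat_{w_3} := \ip{s_e}{c_e}$. Output the masked values of the output wires.
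\end{enumerate}
The selection in Stage 3 multiplies each of the four candidates by its indicator bit and adds the results. So once $\zhat_{w_1}$ and $\zhat_{w_2}$ are fixed, the three unopened seals affect no wire except the memory wires that carry them.

\paragraph{The schedule.}
Invocation $t$ of $\chat$ runs Stage 1 for $D_{t+4}$, Stage 2 for $D_{t+2}$, and Stage 3 for $D_t$. At the start of invocation $t$ the memory holds exactly
\begin{equation}\label{eq:memory}
\begin{array}{ll}
(M_e,S_e) \mbox{ for the entries of } D_{t+2} \mbox{ and } D_{t+3}, \qquad & u_w \mbox{ for } w \in W_{t+3}, \\
(c_e,S_e) \mbox{ for the entries of } D_{t} \mbox{ and } D_{t+1}, & v_w \mbox{ for } w \in W_{t+1}, \\
& \zhat_w \mbox{ for } w \in W_{t-1}.
\end{array}
\end{equation}
The three stages have the data they need, and the memory for invocation $t+1$ consists of their results and of items copied unchanged. The circuit is the same for every $t$.

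The setup draws $u_w,v_w$ on $W_0$, runs Stage 1 for $D_1,\ldots,D_4$ and Stage 2 for $D_1,D_2$, and masks the string $(k_0,0)$ to obtain $\zhat$ on $W_0$. It outputs (\ref{eq:memory}) for $t=1$. Each entry costs $O(dm + d\sigma) = O(n^4 + n^2\sigma)$ wires, which gives the size bound in Theorem \ref{thm:main}.

\paragraph{Correctness.}
Call $z_w := \zhat_w + r_w$ the {\em true value} of $w$. By (\ref{eq:open}), every gate satisfies $z_{w_3} = g(z_{w_1},z_{w_2})$. On $W_0$ the true values are $(k_0,0)$, and on public wires $z_w = \zhat_w$. On coin wires they are uniform and independent of all other randomness. Hence $z$ is an execution of $D$ from $(k_0,0)$. The flag stays $0$, so the outputs are those of $C$.

\section{Proof of security}\label{sec:security}

In this section we complete the proof of Theorem \ref{thm:main}. Fix $\cL$, $\lambda$ and $\eps$ as in its statement. From now on ``test'' means $\cL$-test.

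Each step of the hybrid argument concerns two consecutive copies of $D$. For $j \geq 0$, let $E$ be the set of entries of $D_j$ and $D_{j+1}$, and let $F$ be the set of their wires that lie outside $W_{j-1} \cup W_{j+1}$. (For $j=0$, omit $D_0$ and $W_{-1}$.) We note two properties.
\begin{itemize}
\item No gate outside $D_j$ and $D_{j+1}$ touches a wire in $F$.
\item Every gate of $D_j$ and $D_{j+1}$ touches a wire in $F$: its output wire in the case of $D_j$, and its input wires in the case of $D_{j+1}$.
\end{itemize}
We write $u,v$ for the tuples of vectors indexed by $F$, and $s,M,S,c$ for the tuples indexed by $E$. A set as a subscript denotes a subtuple.

\begin{lemma}\label{lem:three}
Fix $u_w,v_w$ for all $w \notin F$, and let $O \subseteq E$. Let $r^0,r^1 \in \F_2^F$ vanish on public wires, and suppose that each entry in $O$ has the same value under the masks $r^0$ as under the masks $r^1$. Let $\E_\theta$ denote expectation over $(u,v,s,M,S,c)$, generated as in \S\ref{sec:compiler} and conditioned on $(r_w)_{w \in F} = r^\theta$. Let $G_1,G_2,G_3$ be $\zo$-valued functions such that
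\begin{enumerate}
\item $G_1$ depends only on $u$, $s$, $M$ and the coins used to generate $S$;
\item $G_2 = G_2(v,M,S)$, and for every fixed $(v,M)$ it is a test of width $2$ in $S$;
\item $G_3 = G_3(c,S)$, and for every fixed $(c,S_O)$ it is a test of width $2$ in $S_{E \setminus O}$.
\end{enumerate}
Then
$$\big|\E_0[G_1G_2G_3] - \E_1[G_1G_2G_3]\big| \leq 3\eta^{1/4}, \qquad \mbox{where } \eta := (|E|+|F|)(d\eps + 8 \cdot 2^{-n}).$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $k_0$ and an adversary, which we may assume is deterministic. Set $x_{q+1} := 0$.

\medskip\noindent{\em The hybrids.}
Let $\rho_1,\rho_2,\ldots$ be independent uniform strings, with one bit for each coin wire of $D$. Given the inputs, let $(y_t,k_t)$ be the outputs and states of $C$ when it starts from $k_0$ and uses the appropriate part of $\rho_t$ as its coins.

In a hybrid we prescribe true values $z_w$ on $W_0$ and on the coin wires. We then run the setup and $\chat$ with $\zhat_w := z_w + r_w$ on those wires, changing nothing else. For $0 \leq j \leq q+1$, the {\em target} of hybrid $H_j$ at time $t$ is the state $(0,1)$ if $t<j$, and the state $(k_t,0)$ if $t \geq j$. In $H_j$:
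\begin{itemize}
\item $W_0$ carries the target at time $0$;
\item for $t \leq j$, the coin wires of $D_t$ carry $\rho = 0$, $y^* = y_t$, and $(k^*,\phi^*) =$ the target at time $t$;
\item for $t>j$, the coin wires of $D_t$ carry $\rho_t$.
\end{itemize}
By induction on $t$, the wires $W_t$ carry the target at time $t$, and the output of invocation $t$ is $y_t$.

In $H_0$ the coins $\zhat_w$ are uniform and independent of all other randomness, so $H_0$ is the real experiment. In $H_{q+1}$ the setup and the first $q$ invocations use only the pairs $(x_t,y_t)$. This is our simulator, and it is efficient. It remains to bound the distance between the views in $H_j$ and $H_{j+1}$, for $0 \leq j \leq q$.

\medskip\noindent{\em Restricting to six invocations.}
For a fixed input sequence, the true values in $H_j$ and $H_{j+1}$ differ only on private wires in $F$. Fix all the strings $\rho_t$, the vectors $u_w,v_w$ for $w \notin F$, and the randomness of all entries outside $E$. Call this data $\omega$; it has the same distribution in both hybrids. Define the {\em window} $I := \{j-4,\ldots,j+1\} \cap \{1,\ldots,q\}$.

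By (\ref{eq:memory}), an invocation $t \notin I$ handles no wire in $F$ and no entry in $E$. So its wire values are determined by $\omega$ and $x_1,\ldots,x_t$, in the same way in both hybrids. The same is true of every output $y_t$. Hence the whole view is a function of $\omega$ and of the tuple $\tau = (\tau_t)_{t \in I}$ of leakage answers in the window, and this function is the same in both hybrids. There are at most $2^{6\lambda}$ tuples $\tau$. We show that the probability of each, given $\omega$, differs between the two hybrids by at most $3\eta^{1/4}$.

Fix $\tau$. Together with $\omega$, it determines all the queries $(x_t,\ell_t)$. By induction on $t$, the answers in the window equal $\tau$ if and only if the execution on these fixed inputs satisfies
\begin{equation}\label{eq:condition}
\ell_t(\mbox{wires of invocation } t) = \tau_t \qquad \mbox{for all } t \in I.
\end{equation}
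We may therefore treat the inputs as fixed. Let $z^0$ and $z^1$ be the resulting true values in $H_j$ and $H_{j+1}$.

\medskip\noindent{\em Fixing the masked values.}
In both hybrids, the masked values on the private wires of $F$ are uniform and independent. On all other wires they are fixed and equal. Condition on any outcome $\zhat$ of the masked values. In $H_{j+\theta}$, for $\theta \in \zo$, this is the same as conditioning on the masks on $F$ being $r^\theta := (\zhat_w + z_w^\theta)_{w \in F}$.

The masked values determine the set $O \subseteq E$ of entries that Stage 3 opens. The opened entry of a gate has value $\zhat_{w_3}$ under both $r^0$ and $r^1$, because both $z^0$ and $z^1$ are consistent with that gate. So the hypotheses of Lemma \ref{lem:three} on $O,r^0,r^1$ hold.

\medskip\noindent{\em The three players.}
Let $G_1$, $G_2$ and $G_3$ be the indicators that the conditions in (\ref{eq:condition}) hold for $t \in \{j-4,j-3\}$, for $t \in \{j-2,j-1\}$, and for $t \in \{j,j+1\}$, respectively. Indices outside $I$ impose no condition. We view the wires as functions of the data that is not yet fixed, with the masked values held at $\zhat$. The following can be read off from the schedule and (\ref{eq:memory}).
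\begin{enumerate}
\item Invocations $j-4$ and $j-3$ run Stage 1 for $D_j$ and $D_{j+1}$. Their other stages concern $D_t$ with $t \leq j-1$, and the vectors $v_w$ in their memory belong to those copies. So their wires depend only on $u$, $s$, $M$ and the coins of the seals.
\item Invocations $j-2$ and $j-1$ run Stage 2 for $D_j$ and $D_{j+1}$. The vectors $u_w$ that they handle belong to $D_{j+2}$ and $D_{j+3}$, and so are fixed. They only copy $S$. So their wires depend only on $(v,M,S)$, and for fixed $(v,M)$ they are a projection of $S$.
\item Invocations $j$ and $j+1$ run Stage 3 for $D_j$ and $D_{j+1}$. The vectors $u_w,v_w$ and matrices $M_e$ that they handle belong to $D_t$ with $t \geq j+2$, and so are fixed. So their wires depend only on $(c,S)$. By the way selection is implemented, for fixed $(c,S_O)$ they are a projection of $S_{E \setminus O}$.
\end{enumerate}
Thus Lemma \ref{lem:three} applies. Averaging over $\zhat$, the probability of $\tau$ differs by at most $3\eta^{1/4}$, as claimed. Summing over $\tau$ and $j$ and averaging over $\omega$ gives
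$$\delta \leq (q+1) \cdot 2^{6\lambda} \cdot \tfrac{3}{2}\, \eta^{1/4}.$$
Since $|E|+|F| = O(|C|)$ and $d = O(n^2)$, this is the bound in the theorem.
\end{proof}

\subsection{Proof of Lemma \ref{lem:three}}

We use two simple facts.

\begin{fact}\label{fact:hash}
Fix $\mu \in \F_2^b$. Let $\kappa$ be uniform in $K_a$, and given $\kappa$ let $N \in \F_2^{(a+1)\times b}$ be uniform subject to $\kappa^\top N = \mu^\top$. Then $N$ is within statistical distance $2^{b-a}$ of uniform.
\end{fact}
\begin{proof}
The last $a$ rows of $N$ form a uniform matrix $\bar N$ that is independent of $\kappa = (1,\bar\kappa)$. The first row is $\mu^\top + \bar\kappa^\top \bar N$, which is uniform given $\bar N$ if $\bar N$ has rank $b$. By a union bound over the nonzero combinations of columns, the rank is smaller with probability at most $2^{b-a}$.
\end{proof}

A {\em dummy} seal consists of $d$ independent encodings of $0$.

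\begin{fact}\label{fact:dummy}
Fix the keys. Suppose a test of width $8$ is applied to at most $|E|$ independently generated seals of these keys. Replacing the seals by independent dummy seals changes its acceptance probability by at most $|E|d\eps$.
\end{fact}
\begin{proof}
Replace the encoded bits one at a time. When all the other encodings are fixed, what remains is a test of width $8$ applied to one encoding.
\end{proof}

Below, all expectations are of quantities in $[-1,1]$. So changing a distribution by $\zeta$ in statistical distance changes an expectation by at most $2\zeta$.

\begin{proof}[Proof of Lemma \ref{lem:three}]
We may assume $\eta \leq 1$. Let $\theta$ be a uniform bit, generate the data conditioned on the masks $r^\theta$, and put $\chi := (-1)^\theta$. The quantity to be bounded is $2|\Delta_0|$, where $\Delta_0 := \E[\chi\, G_1G_2G_3]$.

\medskip\noindent{\em Step 1: remove $G_1$.}
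Let $X$ consist of $u$, $s$, $M$ and the coins of the seals. It is independent of $\theta$. Given $X$ and $\theta$, the vectors $v_w$ are independent, and each is uniform subject to $\ip{u_w}{v_w} = r_w^\theta$.

Given $X$, draw two independent copies $(\theta,v)$ and $(\theta',v')$, and use primes for quantities computed from the second. Thus $c'_e = M_e\beta'_e$, $G_2' = G_2(v',M,S)$ and $G_3' = G_3(c',S)$. Since $G_1$ is a function of $X$, Cauchy--Schwarz gives
\begin{equation}\label{eq:cs1}
\Delta_0^2 \ \leq\ \E_X\left[ \E[\chi\, G_2G_3 \mid X]^2 \right] \ =\ \E[\chi\chi'\, G_2G_2'\, G_3G_3'].
\end{equation}
Put $Y := (u,\theta,v,\theta',v')$. Given $Y$, the triples $(s_e,M_e,S_e)$ are independent and distributed as in \S\ref{sec:compiler}.

\medskip\noindent{\em Step 2: discard the unopened keys.}
We make three changes to the experiment on the right of (\ref{eq:cs1}).

First, replace $S_{E \setminus O}$ by dummy seals. When $Y$, $s$, $M$ and $S_O$ are fixed, $\chi\chi'$ is a constant and $G_2G_2'G_3G_3'$ is a test of width $8$ in $S_{E \setminus O}$. By Fact \ref{fact:dummy}, the expectation changes by at most $|E|d\eps$.

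Second, for $e \notin O$ the key $s_e$ is now used only to draw $M_e$, so we replace $M_e$ by a uniform matrix. By Fact \ref{fact:hash}, applied for each fixed $Y$, this costs at most $2|E|2^{m-d} \leq 2|E|2^{-n}$.

Third, call $Y$ {\em good} if $\beta_e \neq \beta'_e$ for all $e \in E$. The gate of $e$ touches some $w \in F$. Given $u,\theta,\theta'$, the vectors $v_w$ and $v'_w$ are independent, and each is uniform on a set of size at least $2^n$. So $Y$ fails to be good with probability at most $|E|2^{-n}$. We condition on $Y$ being good, at cost $2|E|2^{-n}$.

Let $\Delta_1$ be the expectation of $\chi\chi' G_2G_2'G_3G_3'$ after these changes. Then
\begin{equation}\label{eq:step2}
\Delta_0^2 \leq |\Delta_1| + \eta.
\end{equation}

\medskip\noindent{\em Step 3: remove $G_3$.}
We claim that $V := (s_O,S,c,c')$ is independent of $Y$ in the modified experiment. Fix a good $Y$. The vectors $\beta_e$ and $\beta'_e$ are distinct and both begin with $1$, so they are linearly independent. Extend them to a basis of $\F_2^m$, by a rule that depends only on $\beta_e$ and $\beta'_e$. The matrix $M_e$ is determined by the images of the basis vectors. These are $c_e$, $c'_e$, and the columns of a $(d+1)\times(m-2)$ matrix $N_e$.
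\begin{itemize}
\item If $e \notin O$, these $m$ columns are uniform and independent.
\item If $e \in O$, they are independent given $s_e$. The image of a basis vector $\beta$ is uniform subject to having inner product $\ip{\alpha_e}{\beta}$ with $s_e$.
\end{itemize}
For $e \in O$, the numbers $\ip{\alpha_e}{\beta_e}$ and $\ip{\alpha_e}{\beta'_e}$ are the values of $e$ under $r^\theta$ and $r^{\theta'}$. By hypothesis, both equal a constant that does not depend on $Y$. So the distribution of $V$ is the same for every good $Y$, which proves the claim.

Given $V$, draw two independent copies $(Y,M)$ and $(\tilde Y,\tilde M)$, and use tildes for quantities computed from the second. By the claim, $Y$, $\tilde Y$ and $V$ are mutually independent. Since $G_3G_3'$ is a function of $V$, Cauchy--Schwarz gives
\begin{equation}\label{eq:cs2}
\Delta_1^2 \ \leq\ \E[\chi\chi'\tilde\chi\tilde\chi' \cdot \Gamma], \qquad \mbox{where } \Gamma := G_2(v,M,S)\, G_2(v',M,S)\, G_2(\tilde v,\tilde M,S)\, G_2(\tilde v',\tilde M,S).
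\end{equation}

\medskip\noindent{\em Step 4: discard the opened keys.}
Fix $Y,\tilde Y,M,\tilde M,s_O$ and $S_{E \setminus O}$. The seals $S_O$ are still independently generated seals of the keys $s_O$, because everything else was drawn without reference to their coins. Also, $\Gamma$ is a test of width $8$ in $S_O$. By Fact \ref{fact:dummy}, we may replace $S_O$ by dummy seals at cost $|E|d\eps$. Now $S$ is independent of all the other variables.

Next, fix only $Y$ and $\tilde Y$. The pair $(M_e,\tilde M_e)$ is determined by the two bases from Step 3 and by the $(d+1)\times(2m-2)$ matrix
$$Q_e := \big[\, c_e \ \ c'_e \ \ N_e \ \ \tilde N_e \,\big].$$
The matrices $Q_e$ are independent. For $e \notin O$, $Q_e$ is uniform. For $e \in O$, the key $s_e$ is uniform in $K_d$, and $Q_e$ is uniform subject to $s_e^\top Q_e$ being a row vector determined by $Y$ and $\tilde Y$. The key is used nowhere else. So by Fact \ref{fact:hash} we may replace every $Q_e$ by a uniform matrix, at total cost $2|E|2^{2m-2-d} \leq 2|E|2^{-n}$.

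\medskip\noindent{\em Step 5: the masks are hidden.}
The bases depend only on $v,v',\tilde v,\tilde v'$. Hence the expectation of $\Gamma$ given $(Y,\tilde Y)$ is now a function of $(v,v',\tilde v,\tilde v')$ alone. Fix $\tilde Y$. It remains to bound $|\E[\chi\chi' h(v,v')]|$ for an arbitrary function $h$ with values in $[0,1]$.

Remove the conditioning on $Y$ being good, at cost $2|E|2^{-n}$. Then $\theta$ and $\theta'$ are independent uniform bits. Given these bits, the two-column matrices $[\,v_w\ \ v'_w\,]$ are independent over $w \in F$. For public $w$ the matrix is uniform. For private $w$ it is uniform subject to $u_w^\top [\,v_w\ \ v'_w\,] = (r_w^\theta, r_w^{\theta'})$, with $u_w$ uniform in $K_n$. By Fact \ref{fact:hash} it is within $2^{2-n}$ of uniform. So at cost $8|F|2^{-n}$ we may take $(v,v')$ to be independent of $(\theta,\theta')$, and then the expectation is $0$.

Adding the costs of Steps 4 and 5, inequality (\ref{eq:cs2}) gives
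$$\Delta_1^2 \leq |E|(d\eps + 4\cdot 2^{-n}) + 8|F|2^{-n} \leq \eta.$$
By (\ref{eq:step2}), $\Delta_0^2 \leq \sqrt\eta + \eta \leq 2\sqrt\eta$. Therefore $2|\Delta_0| \leq 3\eta^{1/4}$.
\end{proof}

\section{Proofs of the corollaries}\label{sec:corollaries}

We begin by turning a hard function into an encoding.

\begin{lemma}\label{lem:encode}
Given a Boolean function $f$ and a distribution $X$, define $\Enc(b) := (X, f(X)+b)$ and $\Dec(x,b') := f(x)+b'$. If $h(\cdot,0)$ and $h(\cdot,1)$ both have correlation at most $\eps$ with $f$ on $X$, then this encoding $\eps$-fools $h$.
\end{lemma}
\begin{proof}
The difference between the acceptance probabilities of $h$ on $\Enc(0)$ and on $\Enc(1)$ is
$$\E\big[(-1)^{f(X)}(h(X,0) - h(X,1))\big] = \tfrac12\, \E\big[(-1)^{f(X)+h(X,1)}\big] - \tfrac12\, \E\big[(-1)^{f(X)+h(X,0)}\big]. \qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equiv}]
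Assume (ii). Apply Theorem \ref{thm:main}, with parameter $n$, to the encoding that Lemma \ref{lem:encode} builds from $f_n$ and $X_n$. Fix $c$, and let $\cL$ consist of the functions with $\lambda \leq n^c$ output bits, each in $\cC_c(n)$. A test of width $8$ is a conjunction of at most $8\lambda$ such bits or their negations, composed with projections. So all tests and their restrictions lie in $\cC_{c'}(n)$ for some constant $c'$, which we take to be at least $33c+3$. For large $n$ we then have $\eps \leq n^{-c'}$. If $\lambda \leq c\log n$ and $|C|,q \leq n^c$, the error is
$$O\big(n^{7c} \cdot (n^{c+2-c'})^{1/4}\big) = O(n^{-c-1/4}),$$
which proves (i). If $\eps \leq 2^{-n^\gamma}$ and $\lambda \leq n^\gamma/25$, the error is at most $\poly(n) \cdot 2^{(6/25 - 1/4)n^\gamma} = 2^{-\Omega(n^\gamma)}$.

Now assume (i). Let $C$ keep a one-bit state $k$ unchanged and output $k \wedge x$ on the input bit $x$. Let $\mu_k$ be the initial memory that the $n$th compiler produces from $k$, and let $X_n := \mu_k$ for a uniform bit $k$. Let $f_n(\mu)$ be the output of $\chat$ on memory $\mu$, input $1$ and all-zero coins. Both $X_n$ and $f_n$ have polynomial-size circuits, and $f_n(\mu_k) = k$ always.

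Given $h \in \cC_c(n)$, consider the adversary that makes the single query $x_1 = 0$ and leaks $h$ of the initial memory. The output is $0$ for both values of $k$, so the two simulated views are identical. Hence for large $n$,
$$\big|\E[(-1)^{f_n(X_n)+h(X_n)}]\big| = \big|\Pr[h(\mu_0) = 1] - \Pr[h(\mu_1) = 1]\big| \leq 2n^{-c}.$$
As $c$ is arbitrary, (ii) follows.
\end{proof}

For Corollary \ref{cor:worst} we garble a worst-case hard computation. Bitansky et al.\ \cite{BGJPVW16} used the same idea to build time-lock puzzles. We need the following standard form of Yao's garbled circuits.

\begin{theorem}[\cite{Yao86}; see \cite{LP09,BHR12}]\label{thm:yao}
Assume that there are one-way functions secure against polynomial-size circuits. For every polynomial-size family of circuits $P_n : \zo^n \to \zo$, there are polynomial-size circuits $\Garb_n(x;\rho)$ and $\Eval_n$ such that
\begin{enumerate}[(a)]
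\item $\Eval_n(\Garb_n(x;\rho)) = P_n(x)$ for all $x$ and $\rho$;
\item for fixed $\rho$, each bit of $\Garb_n(x;\rho)$ depends on at most one bit of $x$;
\item for every $c$, all large $n$, and all $x,x'$ with $P_n(x) = P_n(x')$, no circuit of size $n^c$ distinguishes $\Garb_n(x;\rho)$ from $\Garb_n(x';\rho)$, over uniform $\rho$, with advantage $n^{-c}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor:worst}]
Suppose $\Ptime \subseteq \cC$. Circuit evaluation is in $\Ptime$, so the function $f_n$ in the second half of the previous proof lies in $\cC_c(n)$ for some $c$ and all large $n$. Leaking it reveals $k$, so no family of compilers withstands $\cC$ infinitely often.

Conversely, let the circuits $P_n$ compute a language in $\Ptime \setminus \cC$. If $P_n$ is not constant, fix inputs $x^0,x^1$ with $P_n(x^b) = b$, and set $\Enc_n(b) := \Garb_n(x^b;\rho)$ for uniform $\rho$ and $\Dec_n := \Eval_n$. If $P_n$ is constant, set $\Enc_n(b) := b$. We claim that for every $c$ there are infinitely many $n$ for which $\Enc_n$ $n^{-c}$-fools all of $\cC_c(n)$. Given the claim, the calculation in the previous proof shows that the compilers of Theorem \ref{thm:main} withstand $\cC$ infinitely often.

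Suppose the claim fails for some $c$. Then for every large $n$ there is $h \in \cC_c(n)$ whose acceptance probabilities $p_0,p_1$ on $\Enc_n(0),\Enc_n(1)$ differ by more than $n^{-c}$. Let $P_n$ be non-constant. By (c), for every $x$ the probability that $h$ accepts $\Garb_n(x;\rho)$ is within $n^{-c}/4$ of $p_{P_n(x)}$.

Draw $O(n^{2c+1})$ independent strings $\rho$. By Hoeffding's inequality and a union bound over the $2^n$ inputs, they can be fixed so that, for every $x$, the fraction of them on which $h$ accepts is within $n^{-c}/2$ of $p_{P_n(x)}$. Comparing this fraction with $(p_0+p_1)/2$ computes $P_n(x)$. By (b), this is a threshold of polynomially many copies of $h$ applied to literals and constants. Since $\cC \supseteq \tcz$, the language is in $\cC$, a contradiction.
\end{proof}

For languages in $\oplus\mathrm{L}$, the randomizing polynomials of Ishai and Kushilevitz \cite{IK02} can replace Theorem \ref{thm:yao}. They satisfy (a) and (c) unconditionally, and for fixed $\rho$ they are affine in $x$. The same proof then recovers the existence of a compiler for $\nc^1$ without secure hardware when $\oplus\mathrm{L} \not\subseteq \nc^1$, which is due to Wang \cite{Wan26}.

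The last corollary uses two known results. A polynomial is {\em Boolean-valued} if it maps Boolean inputs into $\zo$.

\begin{theorem}[\cite{Raz87,Smo87}]\label{thm:rs}
For every $\acz[p]$ circuit of size $Z$ and depth $a$ and every $n \geq 1$, there is a distribution on Boolean-valued polynomials over $\F_p$ of degree $O(p(n+\log Z))^a$ that agrees with the circuit on each input with probability at least $1-2^{-n}$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1]{CHLLTV26}}]\label{thm:corr}
Let $b$ be odd. On the uniform distribution, the XOR of $n$ majorities on disjoint blocks of $b$ bits has correlation at most $(4\Delta/\sqrt{b})^n$ with every Boolean-valued polynomial of degree at most $\Delta$ over any field.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor:acp}]
Let $n := A\lambda$ for a large absolute constant $A$. Every test of width $8$, and every restriction of one, is an $\acz[p]$ circuit of depth $a+O(1)$ and size $2^{O(\lambda)}$. Let $\Delta = \poly(\lambda)$ be the degree bound that Theorem \ref{thm:rs} gives for such circuits. Let $f$ be the XOR of $n$ majorities on blocks of $64\Delta^2+1$ bits.

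By Theorems \ref{thm:rs} and \ref{thm:corr}, each such circuit has correlation at most $2^{-n} + 2\cdot 2^{-n}$ with $f$. So Lemma \ref{lem:encode} gives an encoding of size $\poly(\lambda)$ with $\eps = 3\cdot 2^{-n}$. For $|C|,q \leq 2^\lambda$, the error in Theorem \ref{thm:main} is $O(2^{7\lambda}(2^\lambda n^2 2^{-n})^{1/4})$, which is at most $2^{-\lambda}$ when $A$ is large enough.
\end{proof}

\end{document}
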